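\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\hx}{\hat x}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Smooth invisible media]{Smooth invisible media: counterexamples to the anisotropic
Calder\'on problem for Maxwell's equations and for elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the determination of an anisotropic three-dimensional medium from boundary
measurements, for Maxwell's equations at a fixed frequency and for static linear elasticity.
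For the conductivity equation, a smooth medium is determined up to a change of coordinates.
We show that this is false for both systems.

We construct smooth, positive definite media whose boundary measurements are exactly those of a
homogeneous isotropic body, and which are not obtained from it by any change of coordinates. They
can be arbitrarily close to the homogeneous medium, and either equal to it near the boundary or
real analytic. The elasticity tensors have all the classical symmetries. For Maxwell's equations
we also show that every dielectric ball is made exactly invisible by a non-singular coating, and
that no spherically symmetric medium is determined by its boundary data.

The electromagnetic examples apply a different Liouville transformation to each polarization. The
elastic examples come from a four-dimensional family of Dirichlet-to-Neumann maps that is
invariant under layer stripping.
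\end{abstract}

\maketitle

\section{Introduction and main results}

Can a body made of ordinary, non-singular materials be invisible? For Calder\'on's problem
\cite{C} there is one obvious way. A diffeomorphism that fixes the boundary turns a homogeneous
conductor into an anisotropic one with the same Dirichlet-to-Neumann map. The same is true for
Maxwell's equations, as Dolin observed in 1961 \cite{Do}. The invisibility cloaks of
\cite{GLU,PSS,GKLU} are singular limits of this construction.

Much of the theory of inverse boundary problems aims to show that, for regular media, there is no
other way. Astala, Lassas and P\"aiv\"arinta \cite{ALP} studied how degenerate a planar
conductivity can be while remaining visible, that is, determined up to a change of coordinates. In
dimensions three and higher, smooth anisotropic conductivities are now known to be visible
\cite{O1}, whereas bounded measurable ones need not be \cite{O2,CJLT}. For scalar equations with a
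term of order zero there are smooth counterexamples, but uniqueness is restored in the analytic
class \cite{DEHKN}. In all these results the borderline is a matter of regularity.

Less is known for the two basic systems of continuum physics. For Maxwell's equations, Ola,
P\"aiv\"arinta and Somersalo \cite{OPS} proved that a smooth scalar permittivity $\e$ and
permeability $\mu$ are determined at one frequency. The anisotropic results of \cite{KSU} and, in
the time domain, of \cite{KLS} assume that $\e$ and $\mu$ are proportional. In elasticity, smooth
isotropic media in $\R^3$ are determined \cite{O3}, and so are piecewise constant anisotropic
media under geometric conditions \cite{CHN}. Here a general change of coordinates destroys the
symmetries of the tensor \cite{MBW,YG}, so even Dolin's construction is unavailable. Neutral
elastic inclusions, see \cite{NP}, are invisible only for special loadings. In two dimensions,
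Ikehata \cite{Ik} found a kernel for the linearized problem, and Nakamura and Tanuma \cite{NT}
proved a non-uniqueness theorem. To our knowledge, the uniqueness question for smooth anisotropic
media in three dimensions has remained open for both systems.

In this paper we answer it in the negative. The counterexamples are given in Theorems
\ref{thm:vac}, \ref{thm:ball} and \ref{thm:all} for Maxwell's equations, and in Theorem
\ref{thm:el} for elasticity.

The paper is organized as follows. The measurements are defined and the results are stated in the
rest of this section. Section 2 contains the proofs for Maxwell's equations. In Section 3 the
elastic problem is reduced to four ordinary differential equations for five unknown functions, and
in Section 4 these are solved. The lemma that gives smoothness at the center of the ball is proven
in the Appendix.

\subsection{Definition of measurements}

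Let $B(R)\subset\R^3$ be the ball of radius $R$ centered at the origin, with unit outer normal
$\nu$. We write $r=|x|$ and $\hx=x/r$.

An electromagnetic medium is a pair $(\e,\mu)$ of smooth, real, symmetric, positive definite
matrix functions on $\overline{B(R)}$. Fix a frequency $\omega>0$. The Cauchy data set
$\mathcal C(\e,\mu)$ consists of the traces $(\nu\times E,\nu\times H)|_{\p B(R)}$ of all
$L^2$ solutions of
\begin{equation}\label{max}
\nabla\times E=i\omega\mu H,\qquad \nabla\times H=-i\omega\e E\quad\text{in }B(R).
\end{equation}
A diffeomorphism $\Psi$ fixing the boundary pushes each of the two matrices forward by the rule
$\Psi_*\e=(D\Psi\,\e\,D\Psi^t/\det D\Psi)\circ\Psi^{-1}$, and this does not change the Cauchy
data. We call $(\e,\mu)$ and $(\Psi_*\e,\Psi_*\mu)$ \emph{equivalent}. The eigenvalues of
$\e^{-1}\mu$ are preserved by $\Psi_*$. In particular, every medium equivalent to the vacuum
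$(I,I)$ satisfies $\e=\mu$. A medium is \emph{spherically symmetric} if
\[
\e=\e_r(r)\,\hx\otimes\hx+\e_t(r)(I-\hx\otimes\hx),\qquad
\mu=\mu_r(r)\,\hx\otimes\hx+\mu_t(r)(I-\hx\otimes\hx).
\]

An elastic medium is a smooth function $\bC$ on $\overline{B(1)}$ whose values are symmetric,
positive definite operators on the space of symmetric $3\times3$ matrices. Thus $\bC$ has the
major and minor symmetries and is strongly convex. With $e(u)=\frac12(Du+Du^t)$, its
Dirichlet-to-Neumann map is
\[
\Lambda_\bC:\ u|_{\p B(1)}\mapsto(\bC e(u))\nu|_{\p B(1)},\qquad
\nabla\cdot(\bC e(u))=0,\quad u\in H^1(B(1))^3 .
\]

\subsection{Counterexample 1: Invisible electromagnetic media}

Our first example is explicit, and its permeability is scalar.

\begin{theorem}\label{thm:vac}
Let $\theta$ be a smooth odd function on $[-R,R]$ with $\theta(R)=0$, $|\theta|<\pi/2$ and
$\theta'>-\omega$. Set
\[
\rho=r+\frac\theta\omega,\qquad a=\exp\Big(\omega\int_r^R\tan\theta\,dr'\Big),\qquad
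b=\frac1{a\cos\theta},
\]
and define a spherically symmetric medium by
\[
\mu=a^2I,\qquad \e_t=b^2\rho',\qquad \e_r=\frac{b^2\rho^2}{r^2\rho'} .
\]
This medium is smooth and $\mathcal C(\e,\mu)=\mathcal C(I,I)$. It is not equivalent to the
vacuum unless $\theta=0$. It equals the vacuum near $\p B(R)$ if $\theta$ vanishes near $R$, and
it is real analytic if $\theta$ is.
\end{theorem}

When the medium is extended by the vacuum, equality of the Cauchy data means that no incident wave
of frequency $\omega$ is scattered at all. Smooth changes of coordinates can hide a homogeneous
ball only if its parameters satisfy $\e_0=\mu_0$. The next result removes this restriction.

\begin{theorem}\label{thm:ball}
Let $\e_0,\mu_0,R_0>0$ and $R>R_0$ satisfy $R\geq\sqrt{\e_0\mu_0}\,R_0+\pi/(2\omega)$. Then there
is a smooth medium that equals $(\e_0I,\mu_0I)$ in $B(R_0)$, equals the vacuum near $\p B(R)$, and
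satisfies $\mathcal C(\e,\mu)=\mathcal C(I,I)$.
\end{theorem}

The failure of uniqueness is not special to the vacuum.

\begin{theorem}\label{thm:all}
Let $(\e,\mu)$ be any smooth spherically symmetric medium and let $0<r_-<r_+<R$. Then there are
infinitely many pairwise non-equivalent smooth media that coincide with $(\e,\mu)$ outside the
shell $r_-<r<r_+$ and have the Cauchy data set $\mathcal C(\e,\mu)$.
\end{theorem}

Media that act differently on the two polarizations were designed, within ray optics, in
\cite{DTL}. The point of our construction is that the two polarizations can be transformed
exactly, although their equations share two coefficients.

\subsection{Counterexample 2: Invisible elastic media}

We use tensors that are transversely isotropic about the radial direction. They are described by
Love's five moduli $A,C,F,L,N$, which are functions of $r$. With $e_{rr}=\hx\cdot e\hx$,
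\begin{equation}\label{love}
\begin{split}
e:\bC e={}&(A-2N)(\tr e)^2+2N|e|^2+2(F-A+2N)(\tr e)\,e_{rr}\\
&+4(L-N)|e\hx|^2+(A+C-2F-4L)\,e_{rr}^2 .
\end{split}
\end{equation}
The isotropic tensor with Lam\'e moduli $\lambda,\mu$ has $A=C=\lambda+2\mu$, $F=\lambda$ and
$L=N=\mu$. It is strongly convex when $\mu>0$ and $3\lambda+2\mu>0$. The \emph{anellipticity}
\[
\chi=\sqrt{AC}-F-2L
\]
vanishes for isotropic tensors. Our main result for elasticity says that this function can be
prescribed freely, near zero, without any effect on the measurements.

\begin{theorem}\label{thm:el}
Let $\bC_0$ be any constant, isotropic, strongly convex tensor in $\R^3$. There is $h_0>0$ such
that for every $h\in C^\infty([0,1])$ with $\sup|h|<h_0$ there is a smooth, strongly convex tensor
$\bC_h$ of the form \eqref{love} on $\overline{B(1)}$ satisfying
\[
\Lambda_{\bC_h}=\Lambda_{\bC_0},\qquad \chi(r)=r^4h(r^2).
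\]
If $h$ vanishes near $1$, then $\bC_h=\bC_0$ near $\p B(1)$. If $h$ is real analytic, then so is
$\bC_h$. Moreover, $\bC_h\to\bC_0$ in $C^\infty$ as $h\to0$ in $C^\infty$.
\end{theorem}

These media are not isotropic media in disguise. Let $\xi_r$ and $\xi_t$ be the lengths of the
radial and tangential parts of a covector. The determinant of the principal symbol of
$-\nabla\cdot\bC e(\cdot)$ is
\[
(L\xi_r^2+N\xi_t^2)\big(CL\xi_r^4+(AC-F^2-2FL)\xi_r^2\xi_t^2+AL\xi_t^4\big).
\]
The discriminant of the second factor, as a quadratic form in $(\xi_r^2,\xi_t^2)$, is
$\chi\,(AC-F^2)(\sqrt{AC}+F+2L)$. Hence, where $\chi\ne0$, the determinant is not the cube of a
quadratic form. For an isotropic medium it is such a cube, and this property survives every change
of coordinates and every pointwise linear change of the displacement.

\subsection{The borderline of visibility}

The examples can be rescaled and inserted into any body that is homogeneous and isotropic in some
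open set. They therefore give counterexamples in every bounded Lipschitz domain. Together with
\cite{OPS,O3}, they show that for these two systems the borderline of visibility runs between
isotropy and anisotropy. No amount of smoothness or closeness to a homogeneous medium moves it.

We point out the limits of the results. The electromagnetic media are designed for one frequency,
and the elastic problem is static. The media are invisible, but we do not obtain cloaks for
arbitrary contents. Finally, the constructions use spherical symmetry, and they do not decide
whether a generic anisotropic medium is visible.

\section{Proofs for the electromagnetic counterexamples}

\subsection{The two polarizations}

Let $Y$ be a spherical harmonic of degree $l$ and let $\nabla_S$ be the gradient on the unit
sphere. Throughout the paper
\[
\kappa=l(l+1),\qquad X=\hx\times\nabla_SY .
\]
For functions $v,f,g$ of $r$ we have
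\begin{align*}
\nabla\times(r^{-1}vX)&=-\kappa r^{-2}vY\hx-r^{-1}v'\nabla_SY,\\
\nabla\times(fY\hx+r^{-1}g\nabla_SY)&=r^{-1}(g'-f)X .
\end{align*}
Consider a spherically symmetric medium and $l\ge1$. The field $E=r^{-1}vX$, with $H$ given by the
first equation in \eqref{max}, solves \eqref{max} for $r>0$ if and only if
\begin{equation}\label{TE}
\mathcal Lv+\frac{\kappa}{r^2\mu_r}v=0,\qquad
\mathcal Lv:=-\Big(\frac{v'}{\mu_t}\Big)'-\omega^2\e_tv .
\end{equation}
Its Cauchy data depend only on $(v,v'/\mu_t)$ at $r=R$. The fields are in $L^2$ exactly when
$v/r$ and $v'$ are in $L^2(0,R)$. In that case \eqref{max} holds across the origin, since no
non-zero distribution in $H^{-1}(\R^3)$ is supported at a point. The fields with $H=r^{-1}vX$ are
described in the same way, with $\e$ and $\mu$ interchanged.

Every solution is a series of solutions of these two kinds, convergent in $H(\mathrm{curl})$. By
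the Fredholm alternative the Cauchy data set is closed. So it is the closed span of the Cauchy
data of these modes.

For $\kappa=0$ the equations of the two polarizations are the two halves of one system,
\begin{equation}\label{can}
u'=\omega\mu_tw,\qquad w'=-\omega\e_tu .
\end{equation}
We call a complex solution of \eqref{can} \emph{normalized} if the constant
$\operatorname{Im}(\bar uw)$ equals one. Then
\begin{equation}\label{rot}
\operatorname{Im}(\bar uu')=\omega\mu_t,\qquad \operatorname{Im}(\bar ww')=\omega\e_t,
\end{equation}
so both $u$ and $w$ have strictly increasing arguments.

\begin{lemma}\label{lem:liou}
Let $(\e,\mu)$ and $(\tilde\e,\tilde\mu)$ be spherically symmetric media. Let $(u,w)$ and
$(\tilde u,\tilde w)$ be normalized solutions of the corresponding systems \eqref{can} that agree
at $r=R$. Suppose that
\begin{equation}\label{match}
\tilde u=a\cdot(u\circ\rho_1),\qquad \tilde w=b\cdot(w\circ\rho_2),
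\end{equation}
where $a,b$ are smooth positive functions and $\rho_1,\rho_2$ are increasing diffeomorphisms of
$[0,R]$, and that
\begin{equation}\label{radial}
\tilde\mu_r=\frac{a^2\rho_1^2}{r^2\rho_1'}\,\mu_r\circ\rho_1,\qquad
\tilde\e_r=\frac{b^2\rho_2^2}{r^2\rho_2'}\,\e_r\circ\rho_2 .
\end{equation}
Then $\mathcal C(\tilde\e,\tilde\mu)=\mathcal C(\e,\mu)$.
\end{lemma}

\begin{proof}
By \eqref{rot} and \eqref{match}, $\tilde\mu_t=a^2\rho_1'\,\mu_t\circ\rho_1$. Write
$\tilde v=a\cdot(v\circ\rho_1)$. The second order operators
\[
v\mapsto\tilde{\mathcal L}\tilde v\qquad\text{and}\qquad
v\mapsto\frac{\rho_1'}a\,(\mathcal Lv)\circ\rho_1
\]
have the same leading coefficient. Both annihilate the independent functions $u$ and $\bar u$, so
they coincide. By \eqref{radial}, the terms containing $\kappa$ transform with the same factor
$\rho_1'/a$. Thus, for every $l$, the map $v\mapsto\tilde v$ is a bijection between the solutions
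of \eqref{TE} for the two media. It preserves the condition $v/r,\,v'\in L^2(0,R)$.

At $r=R$ the pair $(\tilde v,\tilde v'/\tilde\mu_t)$ is obtained from $(v,v'/\mu_t)$ by a real
$2\times2$ matrix that does not depend on $v$. Taking $v=u$ shows that this matrix fixes
$(u,\omega w)(R)$. It also fixes the conjugate vector, so it is the identity. Hence the Cauchy
data of the first polarization agree. The same argument with $w,b,\rho_2$ applies to the second.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:vac} and \ref{thm:ball}}

For the vacuum we take $u=e^{i\omega r}$ and $w=ie^{i\omega r}$. Let $\rho_1,\rho_2$ be increasing
diffeomorphisms of $[0,R]$ such that $\theta=\omega(\rho_2-\rho_1)$ satisfies $|\theta|<\pi/2$.
Set
\begin{equation}\label{ab}
a=\exp\Big(\omega\int_r^R\rho_1'\tan\theta\,dr'\Big),\qquad b=\frac1{a\cos\theta},\qquad
\tilde\mu_t=a^2\rho_1',\qquad\tilde\e_t=b^2\rho_2' .
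\end{equation}
Then $a'=-\omega\rho_1'a\tan\theta$ and $b'=\omega\rho_2'b\tan\theta$. The functions
$\tilde u=ae^{i\omega\rho_1}$ and $\tilde w=ibe^{i\omega\rho_2}$ therefore satisfy
\[
\tilde u'=\frac{i\omega\rho_1'a}{\cos\theta}\,e^{i\omega\rho_2}=\omega\tilde\mu_t\tilde w,\qquad
\tilde w'=-\frac{\omega\rho_2'b}{\cos\theta}\,e^{i\omega\rho_1}=-\omega\tilde\e_t\tilde u .
\]
They agree with $u,w$ at $r=R$. Define the radial components by \eqref{radial}. By Lemma
\ref{lem:liou}, the resulting medium has the Cauchy data of the vacuum.

\begin{proof}[Proof of Theorem \ref{thm:vac}]
Take $\rho_1=r$ and $\rho_2=\rho$. This gives the medium in the statement. The functions
$a,\e_t,\e_r$ are smooth and even, and so are smooth functions of $r^2$. Since
$\e_r(0)=\e_t(0)$, the difference $\e_r-\e_t$ is divisible by $r^2$. Hence
$\e=\e_tI+r^{-2}(\e_r-\e_t)\,x\otimes x$ is smooth, and it is analytic if $\theta$ is. If
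$\e=\mu$, then $\e_r=\e_t$, that is, $\rho'=\rho/r$. As $\rho(R)=R$, this forces $\theta=0$. The
remaining claim is clear from the formulae.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $n=\sqrt{\e_0\mu_0}$. Since $nR_0<R$, we can choose $\rho_1$ with $\rho_1=nr$ on $[0,R_0]$ and
$\rho_1=r$ near $R$. Consider the functions
$\vartheta\in C_0^\infty((\omega nR_0,\omega R))$ with $|\vartheta|<\pi/2$ and $\vartheta'>-1$.
They form a convex set. Their interval contains an interval $(y_0,y_0+\pi/2)$. Approximating
$y_0+\pi/2-y$ and $y_0-y$ there, we see that $\int\tan\vartheta\,dy$ is unbounded from above and
from below on this set. Hence we can choose $\vartheta$ with
\[
\int\tan\vartheta\,dy=\frac14\log\frac{\mu_0}{\e_0}.
\]
Put $\rho_2=\rho_1+\omega^{-1}\vartheta(\omega\rho_1)$, so that $\rho_2'>0$. The medium given by
\eqref{ab} and \eqref{radial} is the vacuum near $r=R$. In $B(R_0)$ we have $\theta=0$ and
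$a^2=b^{-2}=\sqrt{\mu_0/\e_0}$, so there the medium is $(nb^2I,na^2I)=(\e_0I,\mu_0I)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

Fix a normalized solution $(u,w)$. Let $\Phi(r)\in SL_2(\R)$ be the matrix with rows
$(\operatorname{Re}u,\operatorname{Im}u)$ and $(w_1,w_2)=(\operatorname{Re}w,\operatorname{Im}w)$.
Replace $\mu_t$ by $\tilde\mu_t=\mu_t+q$, with $q$ supported in $(r_-,r_+)$, and keep $\e_t$. Let
$\tilde\Phi$ be the solution of the new system with $\tilde\Phi(R)=\Phi(R)$.

The map $q\mapsto\Phi(r_-)^{-1}\tilde\Phi(r_-)\in SL_2(\R)$ is smooth on $L^1(r_-,r_+)$. Its
differential at zero is
\[
q\mapsto-\omega\int q\begin{pmatrix}w_1w_2&w_2^2\\-w_1^2&-w_1w_2\end{pmatrix}dr .
\]
Since the argument of $w$ is strictly increasing, the functions $w_1^2,w_1w_2,w_2^2$ are linearly
independent. So there are $q_1,q_2,q_3\in C_0^\infty((r_-,r_+))$ whose images span the trace-free
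matrices.

Let $q_0\in C_0^\infty((r_-,r_+))$ be non-negative, with a large maximum and a small integral. By
the implicit function theorem there are small numbers $c_j$ such that $q=q_0+\sum c_jq_j$ gives
$\tilde\Phi(r_-)=\Phi(r_-)$. Then $\tilde\mu_t>0$, the matrix $\tilde\Phi$ is uniformly close to
$\Phi$, and the two are equal outside a compact subinterval of $(r_-,r_+)$. The continuous
arguments of $\tilde u$ and $u$ thus agree outside this subinterval, and so do those of $\tilde w$
and $w$. Set
\[
\rho_1=(\arg u)^{-1}\circ\arg\tilde u,\qquad \rho_2=(\arg w)^{-1}\circ\arg\tilde w .
\]
Then \eqref{match} holds with smooth positive $a,b$. Outside the subinterval $a=b=1$ and
$\rho_1=\rho_2=r$. Formula \eqref{radial} now defines a smooth medium, equal to $(\e,\mu)$ outside
the shell, and Lemma \ref{lem:liou} shows that it has the same Cauchy data.

Finally, $\tilde\mu_t/\e_t$ is an eigenvalue of $\tilde\e^{-1}\tilde\mu$, and its maximum can be
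made arbitrarily large. This gives infinitely many non-equivalent media. \qed

\section{Reduction of the elastic problem to a finite dimensional system}

In elasticity two of the three polarizations are coupled, and no Liouville transformation is
available. We instead look for media in which the Dirichlet-to-Neumann map of every concentric
ball is a rational function of $l$ of a fixed form. The idea goes back to Bargmann's potentials
\cite{Ba}. The leading part of this map is the surface impedance of Lothe and Barnett \cite{LB},
which was used for layer stripping in transversely isotropic media in \cite{NTU}.

\subsection{Separation of variables}

We recall the equations of \cite{TS}. A dot denotes the derivative in $s=\log r$. Let
$\|Y\|_{L^2(S^2)}=1$. The displacement $u=UY\hx+V\nabla_SY$ has the energy
\[
\int\Big[C\dot U^2+2F\dot UT+(A-N)T^2+\kappa L(\dot V-V+U)^2+\kappa(\kappa-2)NV^2\Big]r\,ds,
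\]
where $T=2U-\kappa V$. Its traction on the sphere of radius $r$ is $r^{-1}(PY\hx+S\nabla_SY)$,
where $P=C\dot U+FT$ and $S=L(\dot V-V+U)$. We describe the material by the five numbers
\[
c=1/C,\qquad f=F/C,\qquad k=A-N-F^2/C,\qquad a=1/L,\qquad N .
\]
With $\Theta=fP+kT$, the equations of equilibrium are
\begin{equation}\label{sys}
\begin{aligned}
\dot U&=cP-fT,&\qquad \dot P&=-P+2\Theta+\kappa S,\\
\dot V&=V-U+aS,&\dot S&=-2S-\Theta+(\kappa-2)NV .
\end{aligned}
\end{equation}
We write them as $\dot y=M(l)y$ for $y=(U,V,P,S)$. For $l=0$ only the equations for $U$ and $P$
are relevant. The displacement $u=VX$, with traction $r^{-1}SX$, satisfies
\begin{equation}\label{tor}
\dot V=V+aS,\qquad \dot S=-2S+(\kappa-2)NV .
\end{equation}

We will use these systems for all real $l$. Note that $M(l)=M(l')$, where $l'=-1-l$. The following
facts are immediate from \eqref{sys}.
\begin{itemize}
\item[(E1)] For $\kappa=0$ the subspace $U=P=0$ is invariant, and on it \eqref{sys} reduces to
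\eqref{tor}.
\item[(E2)] For $\kappa=2$ we have $(P+2S)^{\boldsymbol\cdot}=-(P+2S)$.
\item[(E3)] The form $\Omega(y,\tilde y)=U\tilde P-P\tilde U+\kappa(V\tilde S-S\tilde V)$
satisfies
\[
\Omega(My,\tilde y)+\Omega(y,M\tilde y)=-\Omega(y,\tilde y).
\]
\end{itemize}
Moreover, suppose that $m(s)$ is a function with
\begin{equation}\label{m}
N=am^2,\qquad \dot m=3m(am-1).
\end{equation}
Since $\kappa-2=(l-1)(l+2)$, the flow of \eqref{tor} then preserves the relation
\begin{equation}\label{line}
S=m(l-1)V\qquad\text{for every }l .
\end{equation}

\subsection{Materials with a given impedance}

For $z=(\alpha,\beta,\gamma,m)\in\R^4$ and $a>0$ define a material by
\begin{equation}\label{mat}
\begin{gathered}
c=\frac{\beta(2-a\beta)}{\alpha^2},\qquad f=\frac{\gamma(1-a\beta)}\alpha-c\beta,\\
k+N=c\beta^2+2f\beta+a\gamma^2,\qquad N=am^2 .
\end{gathered}
\end{equation}
Substitution shows that the first three equations say precisely that the plane
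\begin{equation}\label{top}
P=\alpha U+\beta V,\qquad S=\beta U+\gamma V
\end{equation}
is invariant under the linear map
\begin{equation}\label{stroh}
(U,V,P,S)\mapsto\big(cP+fV,\ aS-U,\ S,\ (k+N)V-fP\big).
\end{equation}

For an isotropic material put $\eta=-\mu/(\lambda+2\mu)$. Strong convexity means that $\mu>0$ and
$-3/4<\eta<0$. We have
\[
c=-\eta/\mu,\qquad f=1+2\eta,\qquad k=\mu(3+4\eta),\qquad a=1/\mu,\qquad N=\mu,
\]
and \eqref{mat} holds with
\begin{equation}\label{iso}
\alpha=\gamma=\frac{2\mu}{1-\eta},\qquad \beta=-\frac{2\mu\eta}{1-\eta},\qquad m=\mu .
\end{equation}
The points \eqref{iso} form an open subset $\I$ of the plane
$\{\alpha=\gamma,\ \alpha+\beta=2m\}\subset\R^4$. Let $z_0\in\I$ correspond to $\bC_0$. All
constructions below take place in a small neighborhood of $z_0$.

At an isotropic material, the variation of the anellipticity is given by
\begin{equation}\label{dchi}
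2\,\delta\chi=\delta(A+C-2F-4L)
=\delta k+\delta N-4\mu\,\delta f-4\mu^2\delta c+4\mu^2\delta a .
\end{equation}
Here we used $A+C-2F=k+N+(1-f)^2/c$ and $(1-f)/c=2\mu$. Differentiating \eqref{mat} in $a$ at such
a point gives
\[
\p_ac=-\eta^2,\qquad\p_af=2\mu\eta(1+\eta),\qquad\p_a(k+N)=4\mu^2(1+\eta)^2 .
\]
Hence $\p_a\chi=4\mu^2\neq0$, and we may use $\chi$ as a parameter in place of $a$. Thus every
$(z,\chi)$ near $(z_0,0)$ determines a strongly convex material. It depends analytically on
$(z,\chi)$, and it is isotropic when $z\in\I$ and $\chi=0$.

\subsection{A family of polynomial planes}

Let $\V$ be the space of vectors $(U,V,P,S)$ of real polynomials in $l$ of degrees at most
$1,0,2,1$, respectively. The \emph{leading part} of such a vector is the vector of the
coefficients of these degrees. Let $\mathcal P$ be the $13$-dimensional affine space of triples
$(Y_1,Y_2,m)$, where $m\in\R$ and $Y_1,Y_2\in\V$ have the form
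\[
Y_1=(\theta l,\ 1,\ P_1,\ S_1),\qquad Y_2=(\eta(l+1),\ 1,\ P_2,\ S_2),\qquad\theta,\eta\in\R .
\]
To an isotropic material we associate $m=\mu$ and
\begin{equation}\label{Yiso}
\begin{aligned}
Y_1&=\big(l,\ 1,\ 2\mu l(l-1),\ 2\mu(l-1)\big),\\
Y_2&=\big(\eta(l+1),\ 1,\ -\mu(3+4\eta)(l+1),\ 2\mu(1+\eta)(l+1)-\mu\big).
\end{aligned}
\end{equation}
Substituting into \eqref{sys}, we find for this material
\begin{equation}\label{Miso}
MY_1=(l-1)Y_1,\qquad MY_2=(l+1)\big((1+\eta)Y_1+Y_2\big).
\end{equation}
So the vectors \eqref{Yiso} span the classical interior solutions, which are homogeneous of
degrees $l-1$ and $l+1$.

We impose the following conditions on a point of $\mathcal P$.
\begin{itemize}
\item[(a)] $Y_1(0)=(0,1,0,-2m)$ and $Y_2(-1)=(0,1,0,-m)$.
\item[(b)] $P_i(1)+2S_i(1)=0$ for $i=1,2$.
\item[(c)] $\Omega(Y_1(l),Y_2(l))=0$ for all $l$.
\item[(d)] $\det\big[\Omega(Y_i(\tfrac12),Y_j(-\tfrac32))\big]_{i,j=1}^2=0$.
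\end{itemize}

\begin{lemma}\label{lem:M}
Near the point \eqref{Yiso} given by $\bC_0$, conditions {\rm(a)--(d)} define a four-dimensional
analytic submanifold $\M\subset\mathcal P$. The vector $z=(\alpha,\beta,\gamma,m)$ is a coordinate
on $\M$, where \eqref{top} is the plane spanned by the leading parts of $Y_1$ and $Y_2$. The
points $z\in\I$ correspond to \eqref{Yiso}. A curve through a point of $\M$ along which
{\rm(a)--(d)} hold to first order is tangent to $\M$.
\end{lemma}

\begin{proof}
The linear conditions (a) and (b) say that
\begin{equation}\label{PS}
\begin{aligned}
P_1&=l(p_1l+q_1),& S_1&=\sigma_1l-2m,& q_1&=4m-p_1-2\sigma_1,\\
P_2&=(l+1)(p_2l+q_2),& S_2&=\sigma_2(l+1)-m,& q_2&=m-p_2-2\sigma_2 .
\end{aligned}
\end{equation}
Then
\[
\Omega(Y_1,Y_2)=\kappa\big[(\theta p_2-\eta p_1+\sigma_2-\sigma_1)l
+\theta q_2-\eta q_1+\sigma_2+m\big].
\]
Since $\theta\neq\eta$, the span of the leading parts $(\theta,1,p_1,\sigma_1)$ and
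$(\eta,1,p_2,\sigma_2)$ is the graph of a $2\times2$ matrix. The coefficient of $l$ in the bracket
is $\theta-\eta$ times the difference of the off-diagonal entries of this matrix. It vanishes
exactly when we can write
\begin{equation}\label{psig}
p_1=\alpha\theta+\beta,\quad\sigma_1=\beta\theta+\gamma,\quad
p_2=\alpha\eta+\beta,\quad\sigma_2=\beta\eta+\gamma .
\end{equation}
The rest of (c) is then the equation $G_1=0$, where
\[
G_1=\beta(2\eta-\theta)+\gamma(1-2\theta+2\eta)+m(1+\theta-4\eta).
\]
Using $ll'=(l+1)(l'+1)=-\kappa$, and (c) in the last two lines, we compute
\begin{align*}
\Omega(Y_1(l),Y_1(l'))&=(l'-l)\,\kappa\,(\gamma-\alpha\theta^2),\\
\Omega(Y_2(l),Y_2(l'))&=(l'-l)\,\kappa\,(\gamma-\alpha\eta^2),\\
\Omega(Y_1(l),Y_2(l'))&=(l'-l)\,l\,\big((\gamma-\alpha\theta\eta)l-m\big),\\
\Omega(Y_2(l),Y_1(l'))&=(l'-l)\,l'\,\big((\gamma-\alpha\theta\eta)l'-m\big).
\end{align*}
The determinant of this matrix is
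\[
(2l+1)^2\kappa\,\big[m(m+\gamma-\alpha\theta\eta)-\kappa\alpha\gamma(\theta-\eta)^2\big].
\]
At $l=1/2$ we have $\kappa=3/4$, so (d) is the equation $G_2=0$, where
\[
G_2=4m(m+\gamma-\alpha\theta\eta)-3\alpha\gamma(\theta-\eta)^2 .
\]
At the points \eqref{iso}, with $\theta=1$, both $G_1$ and $G_2$ vanish, and \eqref{PS} and
\eqref{psig} give \eqref{Yiso}. At these points
\[
\p_\theta G_1=-(\mu+\gamma)\neq0,\qquad\p_\eta G_1=0,\qquad\p_\eta G_2=8\mu\alpha\neq0 .
\]
Hence $G_1=G_2=0$ determines $(\theta,\eta)$ as an analytic function of $z$. At each step we
solved equations whose differentials are independent, which proves the last claim too.
\end{proof}

From now on $Y_1,Y_2$ denote the functions of $z$ given by Lemma \ref{lem:M}. The next result is
the key to the construction. It says that layer stripping preserves $\M$, whatever the value of
$\chi$.

\begin{proposition}\label{prop:flow}
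Near $(z_0,0)$ there are an analytic map $\X(z,\chi)\in\R^4$ and a $2\times2$ matrix
$B=lB^1+B^0$, analytic in $(z,\chi)$, such that for the material determined by $(z,\chi)$
\begin{equation}\label{flow}
M(l)Y_i=(\p_zY_i)\,\X+\sum_{j=1}^2B_{ij}Y_j,\qquad i=1,2,\quad l\in\R .
\end{equation}
The last component of $\X$ is $3m(am-1)$. If $z\in\I$ and $\chi=0$, then $\X=0$ and \eqref{flow}
reduces to \eqref{Miso}.
\end{proposition}

\begin{proof}
Fix $(z,\chi)$. By \eqref{sys}, applying $M$ to an element of $\V$ raises each of the four degree
bounds by one, and acts on the leading parts by the map \eqref{stroh}. The plane \eqref{top} is
invariant under this map. Hence there is a unique matrix $B^1$ with
$MY_i-l\sum_jB^1_{ij}Y_j\in\V$. Since $\theta\ne0$ and $\eta\ne0$, there is then a unique $B^0$
such that the vectors
\[
Z_i=MY_i-\sum_jB_{ij}Y_j
\]
have zero $V$-component, the $U$-component of $Z_1$ vanishes at $l=0$, and the $U$-component of
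$Z_2$ vanishes at $l=-1$. Thus
\[
\big(Y_1+sZ_1,\ Y_2+sZ_2,\ m(s)\big),\qquad m(s)=m+3m(am-1)s,
\]
is a curve in $\mathcal P$. For every fixed $l$,
\begin{equation}\label{first}
Y_i+sZ_i=\sum_j(\delta_{ij}-sB_{ij})\,e^{sM}Y_j+O(s^2).
\end{equation}

We check that (a)--(d) hold to first order along this curve. Condition (b) follows from
\eqref{first} and (E2), and (c) follows from \eqref{first} and (E3). So does (d), because
$M(\frac12)=M(-\frac32)$ and a change of basis multiplies the determinant by a scalar.

For (a), take first $l=0$. The pair $(1,-2m)$ lies on the line \eqref{line} for the value $l=-1$,
which also has $\kappa=0$. By (E1) and \eqref{m}, the vector $e^{sM}Y_1(0)$ is a multiple of
$(0,1,0,-2m(s))$, up to $O(s^2)$. Comparing the $U$-components in \eqref{first} gives
$B_{12}(0)=0$, since $\eta\neq0$. Comparing the $V$-components shows that
$Y_1(0)+sZ_1(0)=(0,1,0,-2m(s))+O(s^2)$. The condition at $l=-1$ is obtained in the same way, from
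$\theta\neq0$ and the line \eqref{line} for the value $l=0$.

By Lemma \ref{lem:M} the curve is tangent to $\M$. Let $\X$ be its velocity in the coordinate $z$.
This gives \eqref{flow}. The last claim follows from \eqref{Miso} and the uniqueness of $B$.
\end{proof}

\section{Construction of the invisible elastic media}

We now have to solve $\dot z=\X(z,\chi)$ inwards, starting from $z=z_0$ at $r=1$. Layer stripping
is in general unstable in this direction. We show that on $\M$ it is stable, and that the decaying
modes behave like $r^2$, as smoothness at the origin requires.

\subsection{The linearized system}

\begin{lemma}\label{lem:eig}
At every point of $\I$ near $z_0$, the matrix $J=\p_z\X(z,0)$ is diagonalizable with eigenvalues
$0,0,2,2$.
\end{lemma}

\begin{proof}
Since $\X(\cdot,0)$ vanishes on $\I$, the kernel of $J$ has dimension at least two. It therefore
suffices to find two independent linear functionals $\ell$ with $\ell\circ J=2\ell$.

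Let $\delta z\in\R^4$, and let $\delta Y_i$, $\delta M$, $\delta B$ be the corresponding variations
with $\chi=0$ kept fixed. Differentiating \eqref{flow} for $i=1$ and using \eqref{Miso}, we obtain
\begin{equation}\label{lin}
(\p_zY_1)J\delta z=(M-l+1)\,\delta Y_1+\delta M\,Y_1-\sum_j\delta B_{1j}Y_j .
\end{equation}
For $l\in\{-\frac12,-\frac32\}$ define
\[
\ell_l(\delta z)=\Omega\big(Y_1(l'),\delta Y_1(l)\big).
\]
For both values of $l$, the vector $Y_1(l')$ lies in the span of $Y_1(l)$ and $Y_2(l)$. Indeed,
$l'=l$ in the first case, and in the second \eqref{Yiso} gives
\begin{equation}\label{res}
Y_1(\tfrac12)=-\frac{1+\eta}{3-\eta}\,Y_1(-\tfrac32)+\frac4{3-\eta}\,Y_2(-\tfrac32).
\end{equation}

We pair \eqref{lin} with $Y_1(l')$. The last sum drops out by (c). Since
$MY_1(l')=(l'-1)Y_1(l')$, property (E3) shows that the first term on the right contributes
$(1-l-l')\,\ell_l(\delta z)=2\,\ell_l(\delta z)$. For the second term, \eqref{sys} gives
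\[
\Omega(\tilde y,\delta M\,y)=-\delta c\,P\tilde P+\delta f\,(P\tilde T+T\tilde P)
+\delta k\,T\tilde T-\kappa\,\delta a\,S\tilde S+\kappa(\kappa-2)\,\delta N\,V\tilde V .
\]
For $y=Y_1(l)$ and $\tilde y=Y_1(l')$ we have
\[
P=-2\mu T,\qquad\tilde P=-2\mu\tilde T,\qquad T\tilde T=\kappa(\kappa-2),\qquad
S\tilde S=4\mu^2(2-\kappa).
\]
By \eqref{dchi}, the second term is therefore $2\kappa(\kappa-2)\,\delta\chi=0$. Hence
$\ell_l\circ J=2\ell_l$.

It remains to show that the two functionals are independent. Put
\[
\xi_1=\delta\alpha+2\delta\beta+\delta\gamma,\qquad
\xi_2=\eta\,\delta\alpha+(1+\eta)\delta\beta+\delta\gamma .
\]
As $\eta\neq1$, the functionals $\xi_1,\xi_2,\delta m$ are independent. From \eqref{PS} and
\eqref{psig} we get
\[
\Omega(Y_1,\delta Y_1)=l(l-1)(\xi_1l+2\delta m),\qquad
\Omega(Y_2,\delta Y_1)=\kappa(l-1)\,\xi_2 .
\]
For the second formula, note that $\Omega(Y_2,\delta Y_1)$ is $\kappa$ times a polynomial of
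degree at most one, with leading coefficient $\xi_2$. By (c) it equals $\Omega(Y_1,\delta Y_2)$,
and this vanishes at $l=1$ by (b), because $Y_1(1)=(1,1,0,0)$.

Thus $\ell_{-1/2}$ is a non-zero combination of $\xi_1$ and $\delta m$. By \eqref{res},
$\ell_{-3/2}$ contains $\xi_2$ with a non-zero coefficient. This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:el}}

We use the variable $t=r^2$, so that $d/ds=2t\,d/dt$. By Lemma \ref{lem:eig} and Lemma
\ref{lem:app} of the Appendix, for small $h$ there is $z\in C^\infty([0,1])$, close to $z_0$, with
\begin{equation}\label{ode}
2t\,\frac{dz}{dt}=\X\big(z,t^2h(t)\big),\qquad z|_{t=1}=z_0,\qquad z|_{t=0}\in\I .
\end{equation}
Let $\bC_h$ be the tensor \eqref{love} whose moduli at radius $r$ are those determined by
$(z(t),t^2h(t))$. It is strongly convex and has the prescribed anellipticity.

\smallskip
\emph{Step 1. Regularity.} The moduli are smooth functions of $t$, and they are isotropic at
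$t=0$. So $F-A+2N$, $L-N$ and $\sqrt A-\sqrt C$ are divisible by $t$. Moreover,
\[
A+C-2F-4L=2\chi+(\sqrt A-\sqrt C)^2
\]
is divisible by $t^2$. Since $t\,e_{rr}=x\cdot ex$ and $t|e\hx|^2=|ex|^2$, formula \eqref{love}
shows that $\bC_h$ is smooth on the closed ball. The claims on analyticity and on convergence to
$\bC_0$ follow in the same way from Lemma \ref{lem:app}. If $h=0$ on $[t_1,1]$, then $z=z_0$ there
by uniqueness for \eqref{ode}, so $\bC_h=\bC_0$ for $r^2\ge t_1$.

\smallskip
\emph{Step 2. The modes $UY\hx+V\nabla_SY$.} Let $l\geq1$. By \eqref{flow} and \eqref{ode}, the
function
\[
y(s)=g_1(s)Y_1(l)+g_2(s)Y_2(l),
\]
with $Y_i$ evaluated along $z$, solves \eqref{sys} whenever $\dot g_j=\sum_ig_iB_{ij}$. As
$s\to-\infty$, the matrix $B$ tends to a matrix of the form \eqref{Miso}, whose eigenvalues $l-1$
and $l+1$ are non-negative. Hence $y$ and $\dot y$ are $O(r^{-1/4})$ as $r\to0$. The corresponding
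displacement has gradient $O(r^{-5/4})$, so it belongs to $H^1(B(1))^3$. It solves the elasticity
system in the punctured ball, and hence in the whole ball, since a point has zero capacity.

At $r=1$ we have $z=z_0$. So the boundary values $(U,V,P,S)$ of these solutions fill the plane
spanned by the vectors \eqref{Yiso} for $\bC_0$, whatever $h$ is. This plane is a graph over
$(U,V)$, because $l-\eta(l+1)>0$. Thus the action of $\Lambda_{\bC_h}$ on the span of $Y\hx$ and
$\nabla_SY$ does not depend on $h$.

\smallskip
\emph{Step 3. The radial mode.} For $l=0$, the $(U,P)$-part of the same solutions satisfies
$P=(q_2/\eta)U$, and hence $\dot U=(cq_2/\eta-2f)U$. The coefficient tends to $1$ as
$s\to-\infty$, so the displacement is in $H^1$. At $r=1$ the ratio $q_2/\eta$ does not depend on
$h$.

\smallskip
\emph{Step 4. The modes $VX$.} By Proposition \ref{prop:flow}, the function $m(s)$ satisfies
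\eqref{m}. For $l\ge1$ we therefore get a solution of \eqref{tor} by taking $S=m(l-1)V$ and
$\dot V=(1+am(l-1))V$. The last coefficient tends to $l$ as $s\to-\infty$, so again the
displacement is in $H^1$. At $r=1$ the ratio $S/V=m(l-1)$ does not depend on $h$.

\smallskip
For $h=0$ we have $z\equiv z_0$ and $\bC_h=\bC_0$. The vector spherical harmonics span a dense
subspace of $H^{1/2}(\p B(1))^3$, so Steps 2--4 give $\Lambda_{\bC_h}=\Lambda_{\bC_0}$. \qed

\appendix
\section{A singular boundary value problem}

The following lemma is a variant of the classical Briot--Bouquet theorem.

\begin{lemma}\label{lem:app}
Let $\X(z,\chi)\in\R^4$ be real analytic near $(z_0,0)$, and let $\I$ be a neighborhood of $z_0$
in a two-dimensional plane. Assume that for every $\zeta\in\I$ we have $\X(\zeta,0)=0$, and that
$J_\zeta=\p_z\X(\zeta,0)$ is diagonalizable with eigenvalues $0,0,2,2$. If $h\in C^\infty([0,1])$
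and $\sup|h|$ is small enough, then \eqref{ode} has a solution $z\in C^\infty([0,1])$. It is real
analytic if $h$ is. For every $j\geq0$, we have $z\to z_0$ in $C^j$ as $h\to0$ in $C^j$.
\end{lemma}

\begin{proof}
The matrix $\Pi_\zeta=J_\zeta/2$ is a projection whose kernel is the tangent plane of $\I$. We
look for a solution in the form
\[
z(t)=\zeta+t\,\Pi_\zeta v+t^2w(t),\qquad\zeta\in\I,\quad v\in\operatorname{ran}\Pi_{z_0}.
\]
By Taylor's formula,
\[
\X\big(\zeta+t\Pi_\zeta v+t^2w,\,t^2h\big)=2t\,\Pi_\zeta v+t^2J_\zeta w+2t^2G(t,\zeta,v,w,h).
\]
Here $G$ is analytic, and it vanishes together with its derivatives in $(\zeta,v,w)$ when $v$, $w$
and $h$ are zero. The differential equation becomes $tw'+(2-\Pi_\zeta)w=G$. For continuous $w$
this is equivalent to
\begin{equation}\label{int}
w(t)=\int_0^1\big(\tau(I-\Pi_\zeta)+\Pi_\zeta\big)\,
G\big(\tau t,\zeta,v,w(\tau t),h(\tau t)\big)\,d\tau .
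\end{equation}

Let $\mathcal B$ be one of the spaces $C^j([0,1])$, or the space of bounded holomorphic functions
on the unit disc. By the implicit function theorem, \eqref{int} has a unique small solution
$w\in\mathcal B$ when $\zeta-z_0$, $v$ and $\|h\|_{\mathcal B}$ are small. It depends smoothly on
these data, and its derivative in $(\zeta,v)$ vanishes at $(\zeta,v,h)=(z_0,0,0)$. The boundary
condition reads
\[
\zeta+\Pi_\zeta v+w(1)=z_0 .
\]
Since $\R^4$ is the direct sum of the kernel and the range of $\Pi_{z_0}$, this equation can be
solved for $(\zeta,v)$, again by the implicit function theorem. Taking $\mathcal B=C^0$ gives
existence, and taking $\mathcal B=C^j$ gives the claim on convergence.

For $t>0$ the differential equation is regular, so $z$ is smooth there, and analytic if $h$ is. To
treat $t=0$, note that for $0<\tau<1$ the function $\tau^2w(\tau t)$ solves \eqref{int} with the
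data $(\zeta,\tau v,\tau^2h(\tau t))$. For any fixed $j$, the last two of these are small in $C^j$
when $\tau$ is small, and the required smallness of $\zeta-z_0$ is not an obstacle, as the
argument above applies equally at the base point $\zeta$. By uniqueness in $C^0$, the function
$w$ is of class $C^j$ near zero. If $h$ is analytic, the same argument applies with holomorphic
functions in place of $C^j$.
\end{proof}

\end{document}
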